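\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Qb{\overline{\Q}}
\def\CH{{\mathrm{CH}}}
\def\Gal{{\mathrm{Gal}}}
\def\GL{{\mathrm{GL}}}
\def\End{{\mathrm{End}}}
\def\Hom{{\mathrm{Hom}}}
\def\ord{{\mathrm{ord}}}
\def\dv{{\mathrm{div}}}
\def\cO{{\mathcal O}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cZ{{\mathcal Z}}
\def\ol#1{\overline{#1}}
\def\lra{\longrightarrow}
\def\ot{\otimes}

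\begin{document}

\title[Infinite torsion over $p$-adic fields]
{Infinite torsion in Chow groups of $p$-adic varieties defined over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $X$ be a nonsingular projective variety over a finite extension
$K$ of $\Q_p$. For a long time the torsion in the Chow groups of $X$ was
expected to be finite, and the same question was studied for $K_1$ of curves.
Asakura \cite{A} proved the finiteness for $K_1$ of Tate curves over
subfields of cyclotomic extensions of $\Q_p$, by showing that the $p$-adic
regulator on $K_2$ is onto. Rosenschon and Srinivas \cite{RS}, and Asakura and
Saito \cite{AS1}, then found varieties with infinite torsion. Their
varieties have transcendental moduli. This led Asakura and Sato
(\cite{AS2} \S1) to ask whether finiteness survives in the following form.

\medskip

\noindent{\bf Question.}
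{\it Let $X$ be a nonsingular projective variety over a number field $F$,
and $K$ the completion of $F$ at a finite place.
Is the torsion subgroup of $\CH^m(X_K)$ finite?}

\medskip

\noindent They single out the $p$-primary part as the crucial case.
We show that the answer is no.

\begin{thm}\label{main}
Let $n\geq2$ be an integer. There is a nonsingular projective geometrically
connected fourfold $X$ over $\Q$ such that, for every prime number $p$, the
group $\CH^3(X_{\Q_p})$ has a subgroup isomorphic to
$$\bigoplus_{i=1}^\infty\Z/n .$$
No nonzero element of this subgroup becomes algebraically equivalent to zero
over $\ol{\Q}_p$.
\end{thm}

A single variety thus has infinite torsion over every $p$-adic field. The
primes dividing $n$ are included, and so are the primes of good reduction.
The codimension cannot be lowered, since the $n$-torsion of $\CH^m$ over a
$p$-adic field is finite for $m\leq2$ (\S\ref{earlier}).

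\medskip

The proof has three parts. It rests on classes $\eta\in H^3(X,\Z/n)$ which
extend to proper models in the residue characteristics dividing $n$.
Geometrically, such a class vanishes on every surface. Hence its integral over a
one-cycle defined over a number field $L$, which is an element of
$L^*/n$, obstructs algebraic equivalence over $\Qb$.
In Part I (\S\ref{part1}) we construct such a class on a product $T\times S$ of
two surfaces over a number field. Here $T$ is an elliptic surface, and $S$ is
fibred over an elliptic curve $E$ with two sections whose difference is
torsion in the Picard group. Every one-cycle on $T\times E$ then gives a torsion
one-cycle on $T\times S$.
In Part II (\S\ref{part2}) we apply this to graphs of isogenies from $E$ to
fibres of $T$. Infinitely many of them are rational over any given
$p$-adic completion, because the isogeny class of $E$ returns arbitrarily
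close to $E$. Their integrals are values of one modular function,
and we prove that these values are independent.
In Part III (\S\ref{part3}) we descend to $\Q$ without changing the dimension.

\medskip

The same cycles also answer the finiteness question for Chow groups modulo a
prime.

\begin{thm}[Corollary \ref{modl}]\label{main2}
Let $n\geq 2$. There is a nonsingular projective geometrically connected
threefold $Y$ over $\Q$ such that $\CH^2(Y_K)/l$ is infinite for every prime
$l\mid n$, every prime $p$ and every finite extension $K$ of $\Q_p$.
\end{thm}

Several ideas come from earlier work. Our obstruction
(Proposition \ref{obst}) is a dual form of the argument of Bloch and Esnault
\cite{BE}, with the Artin--Schreier sequence in place of $p$-adic Hodge
theory. Passing from cycles modulo $n$ to torsion cycles by multiplying with a
torsion divisor is due to Schoen \cite{Sch2}. Schreieder \cite{Schr} and
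Alexandrou \cite{Al} used torsion in the N\'eron--Severi group for this purpose.
Graphs of isogenies in the fibres of a modular family appear in \cite{Sch1} and
\cite{BDP}, and Nori \cite{N} used isogenies to obtain infinitely many
independent cycles. The theorems on infinite torsion in
\cite{Sch2}, \cite{Schr}, \cite{Al} and \cite{RS} need a very general
variety. Here that assumption is removed, and the cycles are kept rational over a
fixed local field.

Our torsion has bounded exponent and does not come from a failure of
surjectivity of a regulator. We do not settle the Question for $m=2$ or for
zero-cycles, nor its analogue for $K_1$ of curves; see \S\ref{earlier}.

\medskip

The obstruction is set up in \S\ref{prelim}, and \S\ref{modular} contains what
we need about modular curves. Theorem \ref{main} is proved in
\S\ref{part1}--\S\ref{part3}, and its consequences are drawn in \S\ref{appl}.

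\section{Preliminaries on one-cycles}\label{prelim}
Both theorems for a multiple of $n$ imply them for $n$, so we assume
$12\mid n$. Number fields are subfields of a fixed $\Qb$, and $\ol V$ denotes
the base change of $V$ to $\Qb$. We put $\Lambda=\Z/n$ and write $H^i(V)$ for
\'etale cohomology with constant coefficients $\Lambda$.
We fix a primitive $n$-th root of unity $\zeta$, and use it to identify
$\mu_n$ with $\Lambda$ on schemes over $\Q(\zeta)$. Thus $H^1(L)=L^*/n$ for a
field $L\supset\Q(\zeta)$.

\subsection{The integral of a class of degree three}
Let $V$ be a projective scheme over a number field $L\ni\zeta$, let
$\eta\in H^3(V)$, and let $z$ be a one-cycle on $V$. Suppose that
$W\subset V$ is a closed subscheme which contains the support $|z|$, and that
$\eta$ vanishes on $\ol W$. For instance $W=|z|$ has these properties.
The Hochschild--Serre spectral sequence gives a class
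$$\eta_W\in H^1(L,H^2(\ol W)).$$
Evaluation on $z$ is a Galois equivariant map $[z]:H^2(\ol W)\to\Lambda$.
We put
\begin{equation}\label{pairing}
\langle\eta,z\rangle=[z]_*\eta_W\in H^1(L)=L^*/n .
\end{equation}
By functoriality for $|z|\subset W$, this does not depend on $W$. It is a
homomorphism in $z$, and it is compatible with finite extensions of $L$ and
with closed immersions.

Suppose that $Z\subset V$ is a nonsingular geometrically connected curve and
$\eta|_Z=a\cup\beta$ with $a\in L^*/n$ and $\beta\in H^2(Z)$. Since the
spectral sequence is multiplicative,
\begin{equation}\label{formula}
\langle\eta,Z\rangle=a^{\pm\deg\beta},
\end{equation}
where $\deg\beta$ is the image of $\beta$ in $H^2(\ol Z)=\Lambda$.

\subsection{Integral classes}
For each prime $l\mid n$ we fix a valuation ring $\cO_l$ of $\Qb$ with residue
characteristic $l$. It is strictly henselian. An {\it $l$-model} of a
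projective $\Qb$-scheme $V$ is an $\cO_l$-scheme with generic fibre $V$, obtained
by base change from a proper flat scheme over the discrete valuation ring
$L\cap\cO_l$ for some number field $L$. We impose no regularity on it.

\begin{defn}
A class $\alpha\in H^i(V)$ is {\it integral} if, for each $l\mid n$, its
$l$-primary component extends to an $l$-model of $V$.
\end{defn}

\begin{lem}\label{integral}
\begin{enumerate}
\item Pull-backs and cup products of integral classes are integral.
\item An integral class in $H^i(V)$ is zero if $i>\dim V$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For a morphism $V'\to V$, take the closure of its graph in the product of
two $l$-models. For a cup product, take the closure of the diagonal.

(2) Let $\cV$ be an $l$-model and $V_0$ its closed fibre, so that
$\dim V_0=\dim V=:d$. By proper base change, $H^i(\cV)=H^i(V_0)$.
The scheme $V_0$ is proper over an algebraically closed field of characteristic
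$l$. Its coherent cohomology vanishes above degree $d$, and Frobenius minus the
identity is onto on the finite-dimensional space $H^d(V_0,\cO)$. The
Artin--Schreier sequence gives $H^i(V_0,\Z/l)=0$ for $i>d$. Hence the
$l$-primary part of $H^i(V_0)$ vanishes.
\end{proof}

\begin{prop}\label{obst}
Let $V$ be a projective variety over a number field $L\ni\zeta$, and let
$\eta\in H^3(V)$ be a class whose image in $H^3(\ol V)$ is integral. If a
one-cycle $z$ on $V$ becomes algebraically equivalent to zero over an
algebraically closed extension of $L$, then $\langle\eta,z\rangle=1$ in
$L^*/n$.
\end{prop}
\begin{proof}
By specialization, $z$ is algebraically equivalent to zero over $\Qb$. So it is a
finite sum of differences of two fibres of integral surfaces
$Z_i\subset\ol V\times D_i$ dominating nonsingular connected projective curves
$D_i$ (\cite{Fu} 10.3). Let $W\subset V$ be the closed subset such that $\ol W$ is
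the union of $|z|$ and all Galois conjugates of the images of the $Z_i$.
Then $\dim W\leq2$, so $\eta$ vanishes on $\ol W$ by Lemma \ref{integral}, and
we may use $W$ in \eqref{pairing}. The cycle $z$ is algebraically equivalent to
zero on $\ol W$, hence homologous to zero there (\cite{Fu} 19.1).
Therefore $[z]:H^2(\ol W)\to\Lambda$ is zero.
\end{proof}

Note that the conclusion holds over $L$ itself, although the hypothesis
concerns its algebraic closure.

\subsection{Extension of Kummer classes}
If $V$ is a nonsingular variety over a field containing $\zeta$, and $u$ is a
rational function whose divisor is divisible by $n$, there is a unique class
$[u]\in H^1(V)$ which restricts to the class of $u$ at the generic point.
The next two lemmas let us extend such classes to models.

\begin{lem}\label{extend}
Let $\cV$ be a normal integral scheme, flat and of finite type over
$L\cap\cO_l$, and let $\alpha\in H^1(\cV_L)$. Suppose that for each point $x$ of
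the closed fibre, $\alpha$ vanishes over the fraction field of the strict
henselization of $\cV$ at $x$. Then $\alpha$ extends to $\cV$.
\end{lem}
\begin{proof}
Normalize $\cV$ in the $\Lambda$-torsor $\alpha$. Normalization commutes with
strict henselization, so the result is a trivial $\Lambda$-torsor over each of
these local schemes. It is therefore a $\Lambda$-torsor over $\cV$.
\end{proof}

\begin{lem}\label{root}
Let $a$ be a regular function on a scheme $\cV$. There is an \'etale morphism
$\cN\to\cV$, which is an isomorphism over the closed subscheme $\{n=0\}$, such
that $1+n^3a$ is an $n$-th power on $\cN$.
\end{lem}
\begin{proof}
We have $(1+n^2\tau)^n=1+n^3(\tau+nG(\tau))$ with $G\in\Z[\tau]$. Define
$\cN\subset\cV\times{\mathbb A}^1$ by $\tau+nG(\tau)=a$ and
$1+nG'(\tau)\neq0$.
\end{proof}

\section{Modular curves and isogenies}\label{modular}
\subsection{The curve of level $n$}\label{level}
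We use the following facts from \cite{KM}. Since $n$ is a product of two
coprime integers $\geq3$, elliptic curves over $\Z[\zeta]$-schemes with a
Drinfeld basis $(t_1,t_2)$ of the $n$-torsion with Weil pairing $\zeta$ have a
fine moduli scheme $\cM^\circ$. It is the affine open set $j\neq\infty$ of a
proper flat $\Z[\zeta]$-scheme $\cM$, finite over the projective $j$-line.
Over $\Z[\zeta,1/n]$, the scheme $\cM$ is smooth with geometrically connected
fibres. For an elliptic curve over a discrete valuation ring of characteristic
zero, a basis of the $n$-torsion of the generic fibre extends to a Drinfeld
basis. On the universal curve $\cA\to\cM^\circ$, the section $t_i$ generates a
finite flat subgroup $\langle t_i\rangle$ of order $n$, and
$\cA[n]/\langle t_1\rangle$ is generated by $t_2$.

In characteristic zero, $n:\cA\to\cA$ is a torsor under
$\Lambda t_1\oplus\Lambda t_2$. Let $e_1,e_2\in H^1(\cA_\Q)$ be its two
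components. They are the classes of the isogenies
$$\cA/\langle t_2\rangle\lra\cA,\qquad \cA/\langle t_1\rangle\lra\cA$$
respectively, and $e_1\cup e_2$ generates $H^2$ of each geometric fibre.

Let $\cM'\subset\cM^\circ$ be the open set over which
$\cA[n]/\langle t_1\rangle$ is \'etale. It contains the generic fibre.
Over $\cM'$ this group is constant with generator $t_2$. Hence
{\it $e_2$ extends to $\cA|_{\cM'}$.}

\subsection{The base point}
Choose an integer $j_0$ which is not a singular modulus, and which is an ordinary
$j$-invariant modulo every $l\mid n$. Let $E/\Q$ be an elliptic curve with
invariant $j_0$. Let $F_0\supset\Q(E[n])$ be a number field over which $E$ has
good reduction everywhere. From now on $E$ is regarded over $F_0$, and
$M\supset M^\circ$ denote the fibres of $\cM\supset\cM^\circ$ over $F_0$.

Choose $s_2\in E[n]$ of order $n$ whose $l$-primary component generates the kernel
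of reduction of $E[n]$ at $\cO_l$, for each $l\mid n$. This is possible because the
reductions are ordinary. Complete it to a basis $(s_1,s_2)$ with Weil pairing
$\zeta$. We consider three distinct points of $M(F_0)$:
$$m_0=(E,s_1,s_2),\qquad P=(E,s_2,-s_1),\qquad Q=\text{a cusp}.$$
Let $e\in H^1(E)$ be the restriction of $e_1$ to the fibre over $m_0$.

Fix $l\mid n$ and put $R=F_0\cap\cO_l$. Let $\cP$ and $\cQ$ be the sections of
$\cM_R$ through $P$ and $Q$. By the choice of $s_2$, the isogeny
$E/\langle s_2\rangle\to E$ is \'etale over $R$. Since $j_0$ is an integer, we
obtain:
\begin{equation}\label{base}
\text{$e$ extends to the smooth model of $E$ over $R$},\quad
\cP\subset\cM'_R,\quad \cP\cap\cQ=\emptyset .
\end{equation}

\subsection{Recurrence of the isogeny class}
Let $N\equiv1\bmod n$ be a prime and $H\subset E$ a subgroup of order $N$, defined
over an extension $k$ of $F_0$. Let $\psi_H:E\to E/H$ be the quotient map, and put
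$$m_H=(E/H,\psi_H(s_1),\psi_H(s_2))\in M^\circ(k).$$

\begin{lem}\label{recur}
Let $K$ be a finite extension of the completion of $F_0$ at a finite place, and
$U$ a neighbourhood of $m_0$ in $M(K)$. There is a number field $\Phi$ with the
following property. Every sufficiently large prime $N$ which splits completely in
$\Phi$ satisfies $N\equiv1\bmod n$, and $E_K$ has a $K$-rational subgroup $H$ of
order $N$ with $m_H\in U$.
\end{lem}
\begin{proof}
Let $O$ be the integer ring of $K$, with uniformizer $\pi$ and residue
characteristic $p$. Let $\cE/O$ be the smooth model of $E_K$, and put
$\cE_r=\cE\ot O/\pi^r$. Choose $r$ so that all points of $\cM^\circ(O)$ congruent
to $m_0$ modulo $\pi^r$ lie in $U$.

The endomorphism ring of an elliptic curve over a finite field has rank at least
two. The reduction map $\End(\cE_r)\to\End(\cE_1)$ is injective, and its cokernel
is killed by a power of $p$ (\cite{Ka} Lemma 1.1.3). Hence $\End(\cE_r)$ contains
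an order $\mathfrak o$, of conductor $f$ say, in an imaginary quadratic field.
Let $\Phi$ be the ray class field of that field modulo $nf$.

If $N\nmid pnf$ splits completely in $\Phi$, it is the norm of some
$\alpha\in1+n\mathfrak o$. In particular $N\equiv 1\bmod n$. The kernel of $\alpha$
on $\cE_r$ is \'etale of order $N$, so it lifts to a subgroup $H$ of the finite
\'etale group $\cE[N]$. Now $\alpha$ induces an isomorphism
$(\cE/H)\ot O/\pi^r\cong\cE_r$, which sends $\psi_H(s_i)$ to $\alpha(s_i)=s_i$.
Thus $m_H\equiv m_0\bmod\pi^r$.
\end{proof}

\section{Proof of Theorem \ref{main} : Part I}\label{part1}
In this section we construct a fourfold over $F_0$ with an integral class of
degree three. Whenever a prime $l\mid n$ is fixed, $R$, $\cP$ and $\cQ$ are as in
\eqref{base}.

\subsection{Two functions on $M$}\label{functions}
By Riemann--Roch there are $\phi,\phi'\in F_0(M)$ whose only poles are at $P$
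and $Q$ respectively, with orders prime to $n$. After multiplying them by a
power of $n$, we may assume that for each $l\mid n$ they are regular on
$\cM_R-\cP$ and $\cM_R-\cQ$ respectively.

The curve $E$ has ordinary reduction at infinitely many places. Choose two such
places $v_1\neq v_2$ of $F_0$, prime to $n$, at which $\phi(m_0)$ and $\phi'(m_0)$
are integral and at which $\phi$ and $\phi'$ reduce to nonconstant functions. Put
$$w=1+n^3\phi,\qquad w'=1+n^3\phi'.$$
Adding algebraic integers of $F_0$ to $\phi$ and $\phi'$ preserves all the above
properties. By the Chinese remainder theorem we can therefore arrange that
\begin{equation}\label{orders}
\begin{aligned}
\ord_{v_1}w(m_0)&=1,&\quad \ord_{v_1}w'(m_0)&=0,\\
\ord_{v_2}w(m_0)&=0,&\quad \ord_{v_2}w'(m_0)&=1.
\end{aligned}
\end{equation}

The function $w$ is a unit at every point of the closed fibre of $\cM_R$
outside $\cP$. So its zeros and poles specialize into $\cP$. Likewise those of
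$w'$ specialize into $\cQ$. Hence $\dv(w)$ and $\dv(w')$ have disjoint supports
on $M$.

\subsection{The surface $T$}
Let $B\to M$ be the covering of nonsingular projective curves given by
$$y^n=w/w'.$$
It is totally ramified over $P$, so $B$ is geometrically connected. On $B$ we
have $\dv(w)-\dv(w')=n\,\dv(y)$. As the supports are disjoint, $\dv(w)$ is
divisible by $n$. We put
$$h=[w]=[w']\in H^1(B).$$
Let $B^\circ$ be the inverse image of $M^\circ$, and $T^\circ\to B^\circ$ the
pull-back of the universal elliptic curve. Let $T\to B$ be a nonsingular
projective elliptic surface extending it.

\begin{prop}\label{theta}
There is an integral class in $H^2(\ol T)$ whose restriction to
$\ol{T^\circ}$ is $h\cup e_2$.
\end{prop}
\begin{proof}
Fix $l\mid n$. It is enough to find a class on an $l$-model of $\ol T$ with this
restriction, since we can then add up the $l$-primary components.

Let $\cB$ be the normalization of $\cM_R$ in $F_0(B)$. By Lemma \ref{root} and
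\eqref{base}, at each point of the closed fibre one of $w$, $w'$ is an $n$-th power
in the strict henselization. By Lemma \ref{extend}, $h$ extends to $\cB$.

Let $\cB_1\subset\cB$ be the inverse image of $\cM_R-\cP$, and let $\cN\to\cB_1$ be
given by Lemma \ref{root} for $a=\phi$. The scheme $\cN$ is normal and $h$ vanishes
at its generic points, so $h$ vanishes on $\cN$. Consequently $h$ vanishes on the
closed fibre of $\cB_1$.

Let $\iota:\cU\hookrightarrow\cB$ be the inverse image of $\cM'_R$, and $\cZ$ its
closed complement. Then $\cZ$ is proper over $R$, and $\cZ\subset\cB_1$ by
\eqref{base}. By proper base change, $h$ vanishes on $\cZ\ot\cO_l$. So it lifts to
$$\tilde h\in H^1(\cB\ot\cO_l,\iota_!\Lambda).$$

The open subsets $B$ and $\cU$ of $\cB$ meet in $B^\circ$. Gluing $T$ and
$\cA_\cU$ along $T^\circ$, we get a proper scheme over $B\cup\cU$. By Nagata's
theorem it is a dense open subscheme of an integral scheme $\cT$, proper over
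$\cB$. Then $\cT$ is proper and flat over $R$, its generic fibre is $T$, and the
inverse image of $\cU$ is $\iota':\cA_\cU\hookrightarrow\cT$. By \S\ref{level},
$e_2$ extends to $\cA_\cU$. We can therefore form
$$\tilde h\cup e_2\in H^2(\cT\ot\cO_l,\iota'_!\Lambda).$$
Its image in $H^2(\cT\ot\cO_l)$ is the required class.
\end{proof}

Since cohomology commutes with the limit over number fields, we can fix a number
field $\Omega_0\supset F_0$ and a class $\theta\in H^2(T_{\Omega_0})$ which is
integral over $\Qb$ and satisfies
\begin{equation}\label{thetares}
\theta|_{T^\circ_{\Omega_0}}=h\cup e_2 .
\end{equation}

\subsection{The surface $S$}
Write $e=[g]$ with $g\in F_0(E)^*$. Let $x$ be the coordinate of $\P^1$, and put
$$u=1-n^3x^{-1},\qquad u'=1-n^3x .$$
The function $u'/u$ has a simple zero or pole at each of
$0,\ n^3,\ n^{-3},\ \infty$, and no others. Let $C\to\P^1$ be the cyclic covering
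obtained by extracting its $n$-th root. We define $S$ to be the normalization of
$E\times\P^1$ in the field
$$F_0(E\times\P^1)\bigl(\sqrt[n]{gu'/u}\bigr).$$
Over the \'etale covering $e$ of $E$, the fibration $S\to E$ becomes the product
with $C$. Hence $S$ is a nonsingular projective geometrically connected surface,
smooth over $E$. For each of the four points $a$ above, the divisor $x=a$ on $S$ is
$nD_a$, where $D_a$ is the image of a section $\sigma_a:E\to S$. In particular
\begin{equation}\label{tors}
n(D_0-D_\infty)=\dv(x),
\end{equation}
and the divisors of $u$ and $u'$ on $S$ are divisible by $n$. Put
$c=[u]\in H^1(S)$.

\begin{prop}\label{c}
The class $c$ is integral over $\Qb$, and $\sigma_0^*c=e$, $\sigma_\infty^*c=0$.
\end{prop}
\begin{proof}
Since $gu'/u$ is an $n$-th power on $S$, we have $c=[u']+e$. The two formulas
follow because $u=1$ on $D_\infty$ and $u'=1$ on $D_0$.

Fix $l\mid n$, let $\cE/R$ be the smooth model of $E$, and normalize
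$\cE\times\P^1_R$ in $F_0(S)$. At a point of the closed fibre, $x^{-1}$ or $x$ is
regular. In the first case $u$ is an $n$-th power in the strict henselization, by
Lemma \ref{root}. In the second case $u'$ is an $n$-th power there, and $e$ vanishes
there by \eqref{base}. So Lemma \ref{extend} applies to $c$.
\end{proof}

\subsection{Torsion cycles}
Put
$$Y_0=T\times E,\qquad X_0=T\times S .$$
For a one-cycle $z$ on $Y_0$ over an extension $k$ of $F_0$, define
$$\gamma(z)=(1\times\sigma_0)_*z-(1\times\sigma_\infty)_*z\in\CH^3(X_{0,k}).$$

\begin{prop}\label{gamma}
\begin{enumerate}
\item $n\gamma(z)=0$.
\item Let $z$ be defined over a number field $L\supset\Omega_0$. If $\gamma(z)$ is
algebraically equivalent to zero over an algebraically closed extension of $L$,
then $\langle\theta\times e,z\rangle=1$ in $L^*/n$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The class $\gamma(z)$ is the intersection of the divisor
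$T\times(D_0-D_\infty)$ with the pull-back of $z$ by $X_0\to Y_0$. Use
\eqref{tors}.

(2) The class $\eta=\theta\times c\in H^3(X_{0,L})$ is integral over $\Qb$, by
Propositions \ref{theta} and \ref{c} and Lemma \ref{integral}. Its pull-backs by
$1\times\sigma_0$ and $1\times\sigma_\infty$ are $\theta\times e$ and $0$. Hence
$\langle\theta\times e,z\rangle=\langle\eta,\gamma(z)\rangle$, and this is $1$ by
Proposition \ref{obst}.
\end{proof}

\section{Proof of Theorem \ref{main} : Part II}\label{part2}
Choose a point $b_0\in B(\Qb)$ over $m_0$, and put $F=F_0(b_0)$. The covering
$B\to M$ is \'etale at $b_0$, since $w/w'$ is a unit at $m_0$. The goal of this
section is the following statement.

\begin{thm}\label{overF}
Let $K$ be the completion of $F$ at any finite place. There are one-cycles
$z_1,z_2,\ldots$ on $Y_{0,K}$ such that a finite sum $\sum a_i\gamma(z_i)$ is
algebraically equivalent to zero over $\ol K$ only if $n$ divides every $a_i$.
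\end{thm}

\subsection{Step 1 : Graphs of isogenies}
Let $H\subset E$ be a subgroup of prime order $N\equiv1\bmod n$, and $b\in B$ a
point over $m_H$. The fibre of $T$ over $b$ is $E/H$. Let $z_{H,b}$ be the image of
the closed immersion
$$(\psi_H,{\mathrm{id}}):E\lra T\times E .$$
It is defined over any field over which $H$ and $b$ are.

\begin{lem}\label{value}
Let $H$ and $b$ be defined over a number field $L\supset\Omega_0$, and suppose
that $w$ is a unit at $m_H$. Then
$$\langle\theta\times e,z_{H,b}\rangle=w(m_H)^\kappa\quad\text{in }L^*/n$$
for an integer $\kappa$ prime to $n$.
\end{lem}
\begin{proof}
By \eqref{thetares}, the pull-back of $\theta\times e$ to $E_L$ is
$w(m_H)\cup\psi_H^*e_2\cup e$. The isogeny $\psi_H$ respects the level structures,
so $\psi_H^*e_2$ is the restriction of $e_2$ to the fibre $E$ over $m_0$. Therefore
$\psi_H^*e_2\cup e$ generates $H^2(\ol E)$. Now apply \eqref{formula}.
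\end{proof}

\subsection{Step 2 : Independence of the values}
Apply Lemma \ref{recur} to the completions of $F_0$ at $v_1$ and $v_2$, with
neighbourhoods of $m_0$ on which $w$ and $w'$ have the valuations
\eqref{orders}. Let $\Phi_0$ be the compositum of the two resulting number fields.

\begin{prop}\label{indep}
Let $\Omega$ be a finite Galois extension of $F_0$. Let $N$ be a prime which splits
completely in $\Phi_0$ and is sufficiently large in terms of $\Omega$. Put
$\Omega_N=\Omega(E[N])$, and let $H\subset E(\Qb)$ be any subgroup of order $N$.
Then $w$ and $w'$ are units at $m_H$, and
$$w(m_H)^a\,w'(m_H)^{a'}\in\Omega^*\cdot(\Omega_N^*)^n
\quad\Longrightarrow\quad a\equiv a'\equiv0 \bmod n .$$
\end{prop}
\begin{proof}
Put $F_N=F_0(E[N])$. As $E$ has no complex multiplication, Serre's theorem
\cite{Se} gives $\Gal(\Omega_N/\Omega)=\GL_2(\F_N)$ for large $N$. It follows that
$\Gal(F_N/F_0)=\GL_2(\F_N)$ and
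\begin{equation}\label{product}
\Gal(\Omega_N/F_0)=\Gal(\Omega/F_0)\times\GL_2(\F_N).
\end{equation}
The $N+1$ points $m_H$ are conjugate over $\Omega$. By the choice of $\Phi_0$, the
functions $w$ and $w'$ are units at one of them, hence at all of them.

Write $\rho(H)=w(m_H)^aw'(m_H)^{a'}\in F_N^*$, and suppose that
$\rho(H)\in\omega(\Omega_N^*)^n$ for one $H$ and some $\omega\in\Omega^*$. By
conjugation this holds for all $H$, with the same $\omega$. Thus each ratio
$\rho(H)/\rho(H')$ lies in
$$\ker(F_N^*/n\to\Omega_N^*/n)=\Hom(\Gal(\Omega_N/F_N),\mu_n).$$
By \eqref{product}, $\GL_2(\F_N)$ acts trivially on this group. It acts doubly
transitively on the subgroups of order $N$. Therefore
\begin{equation}\label{ratio}
\text{the class of $\rho(H)/\rho(H')$ in $F_N^*/n$ is the same for all
$H\neq H'$.}
\end{equation}

Fix a place of $F_N$ over $v_1$. It is unramified over $F_0$, because $E$ has good
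reduction and $N$ is large. Let $\ord:F_N^*\to\Z$ be its valuation. By the choice of
$\Phi_0$ and \eqref{orders}, there is an $H_0$ with
$$\ord\, w(m_{H_0})=1,\qquad \ord\, w'(m_{H_0})=0.$$

The functions $w$ and $w'$ have nonconstant reductions at $v_1$. So they are units
at all points of the fibre of $\cM$ at $v_1$ outside a finite set $\Sigma$, which
does not depend on $N$. Let $E_1$ be the reduction of $E$ over an algebraic closure
of the residue field. It is ordinary. For any elliptic curve $A$, the group
$\Hom(E_1,A)$ therefore has rank at most two, and the degree is a positive definite
quadratic form on it. Hence only $O(\sqrt N)$ of its elements have degree $N$.
Distinct subgroups $H$ have distinct reductions, so $m_H$ reduces into $\Sigma$ for
only $O(\sqrt N)$ of the $N+1$ subgroups. For large $N$ we can thus find
$H_1\neq H_2$ at which both $w$ and $w'$ have valuation zero.

The ratios $\rho(H_0)/\rho(H_1)$ and $\rho(H_2)/\rho(H_1)$ have valuations $a$ and
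$0$. By \eqref{ratio}, $n$ divides $a$. The same argument at $v_2$ shows that $n$
divides $a'$.
\end{proof}

\subsection{Step 3 : Proof of Theorem \ref{overF}}
Fix an $F$-embedding $\Qb\subset\ol K$. Since $B\to M$ is \'etale at the
$K$-point $b_0$, the image of $B(K)$ contains a neighbourhood $U$ of $m_0$ in $M(K)$.
Let $\Phi$ be the number field which Lemma \ref{recur} attaches to $U$.

We construct the cycles inductively, each over a number field contained in $K$.
Suppose that $z_1,\ldots,z_{r-1}$ have been found and have the required property.
Let $\Omega$ be a finite Galois extension of $F_0$ containing $F$, $\Omega_0$ and
their fields of definition. It need not be contained in $K$. Take a sufficiently
large prime $N$ which splits completely in $\Phi\Phi_0$. By Lemma \ref{recur} there
are a $K$-rational subgroup $H$ of order $N$ and a point $b\in B(K)$ over $m_H$.
Both are defined over a number field contained in $K$. We put $z_r=z_{H,b}$.

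Suppose that $\sum_{i\leq r}a_i\gamma(z_i)$ is algebraically equivalent to zero over
$\ol K$. All these cycles are defined over
$$L=\Omega_N(y(b)),\qquad y(b)^n=w(m_H)/w'(m_H).$$
For $i<r$, the element $\langle\theta\times e,z_i\rangle$ comes from $\Omega^*$.
So Proposition \ref{gamma} (2) and Lemma \ref{value} give
$$\omega\cdot w(m_H)^{\kappa a_r}\in(L^*)^n\quad\text{for some }\omega\in\Omega^*.$$
By Kummer theory, the kernel of $\Omega_N^*/n\to L^*/n$ is generated by
$w(m_H)/w'(m_H)$. Hence there is an integer $k$ such that
$$w(m_H)^{\kappa a_r+k}\,w'(m_H)^{-k}\in\Omega^*\cdot(\Omega_N^*)^n .$$
By Proposition \ref{indep}, $n$ divides $k$ and $\kappa a_r+k$, and therefore $a_r$.
Then $a_r\gamma(z_r)=0$ by Proposition \ref{gamma} (1), and $n$ divides the other
$a_i$ by the induction hypothesis. This proves Theorem \ref{overF}.

\section{Proof of Theorem \ref{main} : Part III}\label{part3}
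It remains to replace $F$ by $\Q$.

\begin{prop}\label{descent}
Let $V$ be a nonsingular projective geometrically connected variety of dimension
$r\geq2$ over $F$, with an $F$-rational point. There is a nonsingular projective
geometrically connected variety $V'$ of dimension $r$ over $\Q$ with the following
property. For every completion $K$ of $F$ at a place over a prime $p$, there are
homomorphisms
$$t:\CH_1(V_K)\to\CH_1(V'_{\Q_p}),\qquad
s:\CH_1(V'_{\ol K})\to\CH_1(V_{\ol K})$$
such that $s$ preserves algebraic equivalence and
\begin{equation}\label{st}
s(t(z)_{\ol K})=\nu\, z_{\ol K}+\delta(z)\,\xi .
\end{equation}
Here $\nu$ is an integer prime to $n$, $\delta:\CH_1(V_K)\to\Z$ is a homomorphism,
and $\xi$ is a fixed class.
\end{prop}
\begin{proof}
Blow up an $F$-rational point. If $D$ is the exceptional divisor and $A$ is the
pull-back of a very ample divisor, then $nA-D$ is very ample of degree
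$d=n^rA^r-1$. Push-forward from the blow-up is a left inverse of pull-back, so we
may replace $V$ by the blow-up. A general projection then gives a finite flat
morphism $f:V\to\P^r_F$ whose degree $d$ is prime to $n$.

Let $\tau_1,\ldots,\tau_k$ be the embeddings of $F$ in $\Qb$, and let
$f_i:V_i\to\P^r$ be the corresponding conjugates of $f$. Note that $k\geq2$. Using
Weil restriction, put
$$V'={\mathrm{Res}}_{F/\Q}V\times_{{\mathrm{Res}}_{F/\Q}\P^r_F}\P^r_\Q ,
\qquad\text{so that}\quad
\ol{V'}=V_1\times_{\P^r}\cdots\times_{\P^r}V_k .$$
We are free to compose $f$ with an element of $\GL_{r+1}(F)$, and this group is
Zariski dense in $\prod_i\GL_{r+1}(\Qb)$. By Kleiman's transversality theorem for
general translates \cite{Kl}, we may therefore assume that each
$W_i=V_1\times_{\P^r}\cdots\times_{\P^r}V_i$ is nonsingular of dimension $r$.
The theorem of Fulton and Hansen \cite{FH} says that, for a morphism from an
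irreducible complete variety to $\P^r\times\P^r$ with image of dimension $>r$, the
inverse image of the diagonal is connected. Applying it to $W_i\times V_{i+1}$, we
see by induction that every $W_i$ is irreducible. So $V'$ is nonsingular and
geometrically connected.

Let $\pi:V'_F\to V$ be the projection. It is finite and flat of degree $d^{k-1}$.
Define $t=N_{K/\Q_p}\circ\pi^*$ and $s=\pi_*$. Distinct $\Q_p$-embeddings
$\tau:K\to\ol K$ restrict to distinct embeddings of $F$, so they correspond to
distinct factors $V_\tau$ of the fibre product. With $\pi_\tau$ the projection to
$V_\tau$, we have
$$t(z)_{\ol K}=\sum_\tau\pi_\tau^*z^\tau .$$
The term where $\tau$ is the inclusion contributes $d^{k-1}z_{\ol K}$ to
$s(t(z)_{\ol K})$. For every other $\tau$, flat base change gives
$$\pi_*\pi_\tau^*z^\tau=d^{k-2}f^*f_{\tau*}z^\tau=d^{k-2}\deg(f_*z)\,\xi ,$$
where $\xi$ is the pull-back of the class of a line. This proves \eqref{st}.
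\end{proof}

We can now finish the proof of Theorem \ref{main}. The origins of $E$ and of the
fibre of $T$ over $b_0$ give an $F$-point of $Y_0$, and hence one of $X_0$. Let $X$
be the fourfold which Proposition \ref{descent} attaches to $X_{0,F}$.

Given $p$, choose a completion $K$ of $F$ over $p$, and take the cycles $z_i$ of
Theorem \ref{overF}. The classes
$$t(\gamma(z_i))\in\CH^3(X_{\Q_p})$$
are killed by $n$. Since $\delta$ vanishes on torsion, $s$ sends them to
$\nu\gamma(z_i)$. If $\sum a_it(\gamma(z_i))$ is algebraically equivalent to zero
over $\ol{\Q}_p$, Theorem \ref{overF} shows that $n$ divides each $\nu a_i$, and so
each $a_i$. These classes therefore generate a subgroup as in Theorem \ref{main}.
\qed

\section{Applications of Theorem \ref{main}}\label{appl}
\subsection{Chow groups modulo $l$}
Let $Y$ be the threefold over $\Q$ which Proposition \ref{descent} attaches to
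$Y_{0,F}$.

\begin{cor}\label{modl}
Let $l$ be a prime dividing $n$, and $K'$ a finite extension of $\Q_p$ for any $p$.
Then $\CH^2(Y_{K'})/l$ is infinite. So are the kernel of the cycle map
$$\CH^2(Y_{K'})/l\lra H^4(Y_{K'},\mu_l^{\ot2})$$
and the unramified cohomology group $H^3_{\mathrm{nr}}(Y_{K'},\mu_l^{\ot2})$.
\end{cor}
\begin{proof}
Choose $K$ and $z_i$ as above, with $K'\subset\ol K$. The homomorphism
$$\gamma\circ s:\CH^2(Y_{K'})\lra\CH^3(X_{0,\ol K})$$
factors through $\CH^2(Y_{K'})/n$. By \eqref{st} its image contains the elements
$\nu\gamma(z_i)+\delta(z_i)\gamma(\xi)$. The class $\gamma(\xi)$ has finite order,
so by Theorem \ref{overF} the $l$-primary part of the image is infinite. Hence
$\CH^2(Y_{K'})/l^a$ is infinite for some $a$, and then so is $\CH^2(Y_{K'})/l$.

The target of the cycle map is finite. Its kernel is a quotient of
$H^3_{\mathrm{nr}}(Y_{K'},\mu_l^{\ot2})$ by the Bloch--Ogus spectral sequence
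\cite{BO}.
\end{proof}

\subsection{Other corollaries}
\begin{cor}
Let $X$ be as in Theorem \ref{main}. For every prime $l\mid n$ and every $p$-adic
field $K$, the kernel of the cycle map $\CH^3(X_K)\to H^6(X_K,\Z_l(3))$ contains
infinitely many elements of order $l$.
\end{cor}
\begin{proof}
The subgroup of Theorem \ref{main} injects into $\CH^3(X_K)$, and the target is a
finitely generated $\Z_l$-module.
\end{proof}

\begin{cor}
There is a nonsingular projective rational variety $Z$ over $\Q$ such that
$\CH^4(Z_K)$ has infinitely many elements of order $n$ for every $p$-adic field $K$.
\end{cor}
\begin{proof}
Embed $X$ in $\P^9_\Q$ and blow it up. Then $\CH^3(X_K)$ is a direct summand of
$\CH^4(Z_K)$.
\end{proof}

\subsection{Earlier works and remaining questions}\label{earlier}
The closest earlier results are the following.
\begin{enumerate}
\item Rosenschon and Srinivas \cite{RS} constructed a fourfold over a $p$-adic
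field whose group of one-cycles has infinite $l$-torsion for
$l\in\{5,7,11,13,17\}$. It is not defined over a number field.
\item Asakura and Saito \cite{AS1} showed that $\CH_0$ of generic surfaces of degree
at least five, and $SK_1$ of generic curves of genus at least two, can contain
$\Q_l/\Z_l$ over a $p$-adic field. There genericity forces the regulator to vanish
on the primitive cohomology.
\item Schoen \cite{Sch3} and Scavia \cite{Sca} found threefolds over $\Qb$ with
$\CH^2/l$ infinite, and Totaro \cite{T} treated very general complex abelian
threefolds for all $l$. These are statements over algebraically closed fields.
\end{enumerate}

For a nonsingular projective variety $V$ over a $p$-adic field, the $n$-torsion of
$\CH^1(V)$ is a quotient of $H^1(V,\mu_n)$. By the theorem of Merkurjev and Suslin,
that of $\CH^2(V)$ is a subquotient of $H^3(V,\mu_n^{\ot2})$ (see \cite{AS1} \S2).
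Both are finite, and so is the $n$-torsion of $K_1$ of a curve. Infinite
$l$-primary torsion in these groups must therefore contain a divisible subgroup,
which our method cannot produce. In particular, we do not decide whether the
regulators studied in \cite{A} and \cite{AS1} map onto the Bloch--Kato group
$H^1_g$ for every variety defined over a number field.

\end{document}
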